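\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\tm}{\operatorname{time}}
\newcommand{\Path}{\operatorname{Path}}
\newcommand{\nil}{\mathsf{nil}}
\newcommand{\own}{\mathsf{own}}
\newcommand{\sh}{\mathsf{sh}}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}

\title{Distribution-Free Testing of CNFs, Decision Lists\\ and Threshold Functions of Every Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

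\begin{document}
\maketitle

\begin{abstract}
For every constant $k\ge2$, we determine the exponent of $n$ in the query complexity of distribution-free testing of $k$-CNFs, $k$-decision lists and degree-$k$ polynomial threshold functions. Learning any of these classes takes $\Theta(n^k)$ samples. We show that $2$-CNFs can be tested with $O(n\log n/\eps)$ queries, which is optimal up to a factor $n^{o(1)}$. In every other case, testing is essentially as hard as learning. For $2$-decision lists, we prove that for every $\gamma>0$ there is an $\eps>0$ for which $\Omega(n^{2-\gamma})$ queries are needed. For the remaining classes we prove a lower bound of $\tilde\Omega(n^k/\eps)$.
\end{abstract}

\section{Introduction}

A \emph{$k$-CNF} is a conjunction of clauses of at most $k$ literals each, and a \emph{$k$-DNF} is the negation of a $k$-CNF. A \emph{$k$-decision list} is a sequence of rules $(T_1,\beta_1),\ldots,(T_m,\beta_m)$, where $\beta_j\in\{0,1\}$, each $T_j$ is a conjunction of at most $k$ literals, and $T_m$ is empty. On input $x\in\{0,1\}^n$ it outputs $\beta_j$ for the first $T_j$ that $x$ satisfies. A \emph{degree-$k$ polynomial threshold function} (PTF) indicates whether a real polynomial of degree at most $k$ is positive. The first of these classes appears in Valiant's paper on PAC learning \cite{Val84}, and the second is due to Rivest \cite{Riv87}. For constant $k$ the three classes are nested, and each has VC dimension $\Theta(n^k)$. Learning them to constant error therefore takes $\Theta(n^k)$ samples, and membership queries do not help \cite{Tur93}.

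We consider these classes in the \emph{distribution-free testing} model of Goldreich, Goldwasser and Ron \cite{GGR98}. A tester may query an unknown function $f$ and sample an unknown distribution $\calD$. It must tell whether $f$ belongs to the class or is $\eps$-far from it under $\calD$. Since testing reduces to proper learning, $\tilde O(n^k/\eps)$ queries suffice.\footnote{We count both samples and queries to $f$ as queries. In the discussion of earlier work, $\eps$ is a constant.} The main question about the model is which natural classes can be tested with substantially fewer queries than they can be learned.

A series of papers answered this question for $k=1$. Glasner and Servedio \cite{GS09} proved polynomial lower bounds for all three classes. Dolev and Ron \cite{DR11} gave a sublinear tester for conjunctions, and Chen and Xie \cite{CX16} obtained the tight bound $\tilde\Theta(n^{1/3})$. For halfspaces, Blais, Ferreira Pinto Jr.\ and Harms \cite{BFH21} showed that testers restricted to samples need $\tilde\Omega(n)$ of them (see \cite{CFH26} for the exact bound), and Chen and Patel \cite{CP22} showed that queries do not change this. Chen, Fei and Patel \cite{CFP24} settled the last class by testing $1$-decision lists with $\tilde O(n^{11/12})$ queries; they also proved a lower bound of $\tilde\Omega(\sqrt n)$.

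Much less was known for $k\ge2$. The bound of \cite{BFH21} extends to $\tilde\Omega(n^k)$ for degree-$k$ PTFs, but only against testers restricted to samples. When queries are allowed, we know of no earlier superlinear lower bound for any of the three classes, and of no tester that is polynomially better than learning.

\medskip\noindent\textbf{Our Contribution.}
We answer the question for every $k\ge2$. All of our lower bounds hold for adaptive testers with two-sided error. The first shows that the gap between testing and learning found in \cite{CFP24} closes as soon as a rule may have two literals.

\begin{theorem}\label{thm:2dl}
For every $\gamma>0$ there is an $\eps>0$ such that distribution-free testing of $2$-decision lists with distance parameter $\eps$ requires $\Omega(n^{2-\gamma})$ queries. This also holds for monotone $2$-decision lists, in which all literals are positive.
\end{theorem}

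For larger width, and for threshold functions, we match the learning bound up to logarithmic factors.

\begin{theorem}\label{thm:wide}
Let $k$ be a constant and $1/n\le\eps\le1/10$. Distribution-free testing requires $\tilde\Omega(n^k/\eps)$ queries for degree-$k$ PTFs when $k\ge2$, and for $k$-CNFs, $k$-DNFs and $k$-decision lists when $k\ge3$.
\end{theorem}

In the one case left, testing is quadratically easier than learning.

\begin{theorem}\label{thm:2cnf}
There is a one-sided, adaptive, polynomial-time distribution-free tester for $2$-CNFs that makes $O(n\log n/\eps)$ queries. For $1/n\le\eps\le1/32$, every tester for $2$-CNFs makes at least $n/(\eps\,2^{O(\sqrt{\log n})})$ queries. The same bounds hold for $2$-DNFs.
\end{theorem}

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|lll}
 & $k=1$ (earlier work) & $k=2$ & $k\ge3$\\\hline
$k$-CNFs, $k$-DNFs & $\tilde\Theta(n^{1/3})$ \cite{CX16} & $n^{1\pm o(1)}$ & $\tilde\Theta(n^k)$\\
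$k$-decision lists & $\tilde O(n^{11/12})$ \cite{CFP24} & $\Omega(n^{2-\gamma})$, $O(n^2)$ & $\tilde\Theta(n^k)$\\
degree-$k$ PTFs & $\tilde\Theta(n)$ \cite{CP22} & $\tilde\Theta(n^2)$ & $\tilde\Theta(n^k)$
\end{tabular}
\end{center}

Together with the results for $k=1$, the three theorems give a complete classification. Say that one of these classes is \emph{easier to test than to learn} if there is a $\gamma>0$ such that, for every constant $\eps>0$, it can be tested with $O(n^{k-\gamma})$ queries.

\begin{corollary}
Among $k$-CNFs, $k$-decision lists and degree-$k$ PTFs, over all constants $k\ge1$, exactly three classes are easier to test than to learn: conjunctions, $1$-decision lists and $2$-CNFs.
\end{corollary}

In Theorem \ref{thm:2dl} the constant $\eps$ depends on $\gamma$. We do not know whether a single $\eps$ works for all $\gamma$.

Section \ref{sec:prelim} fixes conventions and states the results that we use. Section \ref{sec:warm} proves Theorem \ref{thm:wide}, the simplest of the three, as a warm-up. Sections \ref{sec:alg} and \ref{sec:2cnflb} prove the two halves of Theorem \ref{thm:2cnf}. Section \ref{sec:2dl} proves Theorem \ref{thm:2dl}.

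\subsection{Technical Overview}

Suppose that $f$ is the indicator of a few random strings from a huge set. Queries to $f$ are then useless, because the tester will never guess a $1$-string that it has not sampled. Clauses of width three can verify the computation of a circuit. Using this, we show that a $k$-CNF can store almost any such set of up to $n^k/\mathrm{polylog}(n)$ strings. A random set of $Cn^k$ strings, on the other hand, is far from every degree-$k$ PTF. The tester must therefore estimate the support size of a distribution. Reducing from that problem is the idea of \cite{BFH21}, and the isolation of the $1$-strings is what makes it work against queries.

The argument fails for $2$-CNFs, whose solutions are closed under majority, and here we obtain an algorithm instead. Following the plan of \cite{DR11}, we attach to each $0$-string a clause that explains it, and we look for a sampled $1$-string that violates one of these clauses. There are $O(n^2)$ clauses, so a birthday argument needs $O(n)$ samples. The difficulty is to find the clause. A binary search between two strings may run into implications among the literals, and there can be $\Omega(n^2)$ of these. However, once equivalent variables are merged, the frequencies of the literals in the sample give a topological order of all the implications. If we flip variables in this order, two binary searches find the clause.

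For $2$-decision lists we need a different construction. View the variables as vertices and the rules as ranked edges. The value on a triangle shows the label of its earliest edge, which imposes constraints such as ``$b$ or $b'$ precedes $a$.'' As in \cite{CFP24}, a violation is a cyclic family of such constraints. A tester can follow the constraints by making queries, so we must hide the cycles from this search. We proceed in three steps.
\begin{enumerate}
\item We \emph{lock} an array of $M$ bits inside a slightly larger array. Each bit can be opened by pointing to a constant number of entries. Yet an algorithm that makes $M^{1-\gamma}$ queries learns almost nothing beyond the bits that were opened for it.
\item We write the decoding procedure of the lock as a system of precedence constraints. The system has a cyclic obstruction of constant size for each group of bits that are all equal to $1$. The distribution $\calD$ is supported on the openings, so the tester in effect has only sample access to the bits.
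\item We realize the system by triangles, and fold the resulting graph onto about $\sqrt M$ vertices without creating new triangles.
\end{enumerate}
The lock is related to the locking systems of Kilian, Petrank and Tardos \cite{KPT97}, and its analysis resembles that of tensor products of zero-knowledge codes \cite{BCL22}. The constraints are the AND/OR precedence constraints of scheduling theory \cite{MSS04}. The folding uses the construction of Behrend \cite{Beh46} and Ruzsa and Szemer\'edi \cite{RS78}, which Fei \cite{Fei26} applied to the sample-based testing of triangle-freeness.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notation.}
Logarithms are in base $2$. A \emph{$b$-string} of $f$ is an $x$ with $f(x)=b$. When convenient, we identify a string with its support. Every $k$-CNF is a $k$-decision list, and weighting the rules geometrically shows that every $k$-decision list is a degree-$k$ PTF. The latter class has VC dimension at most $(n+1)^k$. Negating $f$ exchanges $k$-CNFs and $k$-DNFs, so we only discuss CNFs.

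\medskip\noindent\textbf{Distribution-free Testing.}
A function $f$ is \emph{$\eps$-far} from a class $\fC$ under $\calD$ if $\Pr_{x\sim\calD}[f(x)\ne g(x)]\ge\eps$ for all $g\in\fC$. A tester accepts each $f\in\fC$, and rejects each $\eps$-far $f$, with probability at least $2/3$. It is \emph{one-sided} if it always accepts $f\in\fC$. In lower bounds we assume, at the cost of a constant factor, that the tester errs with probability at most $0.01$, and that it first draws $q$ unlabeled samples and then makes $q$ queries.

\subsection{Two Sampling Lemmas}

Call a distribution on $[N]$ \emph{admissible} if all of its nonzero probabilities are at least $1/N$.

\begin{lemma}[\cite{WY19}, as stated in \cite{BFH21}]\label{lem:ssd}
There is a constant $C_0$ such that the following holds for $C_0\sqrt{\log N}/N^{1/4}\le\delta<1/2$. Distinguishing, with probability $2/3$, admissible distributions of support size at most $\delta N$ from those of support size at least $N/2$ requires $\Omega(N\delta^2/\log N)$ samples.
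\end{lemma}

\begin{lemma}[Uniform convergence; see \cite{SSBD14}]\label{lem:vc}
There is a constant $C_1$ such that the following holds. Let $\fC$ have VC dimension at most $V\ge1$, and draw at least $C_1V$ independent samples from any distribution. With probability at least $0.99$, the empirical mean of every $h\in\fC$ is within $1/4$ of its true mean.
\end{lemma}

\section{Warm-up: Lower Bounds from Hidden Strings}\label{sec:warm}

\subsection{A reduction from support size}

Let $\calU$ be a distribution on $\{0,1\}^n$, and let $a_1,\ldots,a_N\sim\calU$ be independent strings, which we call \emph{atoms}. Suppose that for each $J\subseteq[N]$ we have a function $f_J$ determined by $(a_j)_{j\in J}$. For a distribution $\mu$ on $[N]$, let $\calD_\mu$ output a fresh sample of $\calU$ with probability $1/2$, and otherwise output $a_j$ for $j\sim\mu$.

\begin{lemma}\label{lem:reduction}
Let $N$ and $\delta$ be as in Lemma \ref{lem:ssd}, and assume the following.
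\begin{enumerate}
\item[(a)] If $|J|\le\delta N$, then $f_J\in\fC$ with probability at least $0.95$.
\item[(b)] If $\mu$ is admissible with support $J$ and $|J|\ge N/2$, then $f_J$ is $\eps_0$-far from $\fC$ under $\calD_\mu$ with probability at least $0.95$.
\item[(c)] If $I\subseteq J$, and $x$ is computed from $(a_i)_{i\in I}$ and independent randomness, then $f_J(x)\ne f_I(x)$ with probability at most $\eta$.
\end{enumerate}
Then for $\eps\le\eps_0$, testing $\fC$ requires $\Omega\big(\min\{1/\eta,\ (\eps_0/\eps)\cdot N\delta^2/\log N\}\big)$ queries.
\end{lemma}

\begin{proof}
Take a tester with $q\le0.01/\eta$, and put $\theta=\eps/\eps_0$. Given samples from an admissible $\mu$ with support $J$, we draw the atoms ourselves and simulate the tester on $(f_J,\calD)$. Here $\calD$ samples $\calD_\mu$ with probability $\theta$ and otherwise outputs $0^n$. By (a) and (b), the tester's verdict on this pair solves the problem of Lemma \ref{lem:ssd} with probability at least $0.94$.

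Generating $q$ samples of $\calD$ takes $\theta q/2$ samples of $\mu$ in expectation. We give up if more than $50\theta q$ are needed, which has probability at most $0.01$. Let $I$ be the set of indices drawn from $\mu$, and answer all queries with $f_I$. Given the indices, each query of this run is computed from $(a_i)_{i\in I}$ and independent randomness. By (c), all answers agree with $f_J$ except with probability $q\eta\le0.01$. The simulation thus succeeds with probability at least $0.92$, and so $50\theta q=\Omega(N\delta^2/\log N)$.
\end{proof}

\subsection{Storing a dictionary in a $k$-CNF}

Let $B=\lceil\log n\rceil$, and let $\mathbb F$ be a field of characteristic two with $B^2\le|\mathbb F|<2B^2$. A \emph{key} is a pair $(i,\tau)$, where $i\in[m]^k$ is its \emph{index} and $\tau$ is a polynomial over $\mathbb F$ of degree less than $B$. We take $m$ to be a power of two, so keys correspond to the bit strings of a fixed length. There is a circuit of $O(m|\mathbb F|^2)+\mathrm{polylog}(n)$ NAND gates that reads a key and computes the indicator bits
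\[
u_{j,a}=[\,i_j=a\,]\quad(j<k,\ a\in[m]),\qquad
v_{a,\alpha,\beta}=[\,i_k=a\text{ and }\tau(\alpha)=\beta\,]\quad(a\in[m],\ \alpha,\beta\in\mathbb F).
\]
We can therefore choose $m=\Theta(n/\log^4n)$ so that the circuit has at most $n$ inputs and gates in total. The \emph{transcript} of a key lists the values of all inputs and gates, padded with zeros to length $n$. Let $\Lambda$ be the set of transcripts. Then $|\Lambda|\ge|\mathbb F|^B=n^{\omega(1)}$.

The polynomials serve as a superimposed code in the sense of Kautz and Singleton \cite{KS64}.

\begin{lemma}\label{lem:dictionary}
Suppose that $A\subseteq\Lambda$ contains at most $B$ transcripts with any given index. Then the indicator of $A$ is a $k$-CNF if $k\ge3$, and a degree-$k$ PTF if $k\ge2$.
\end{lemma}

\begin{proof}
For each index $i$ and each $(\alpha,\beta)$ such that no key $(i,\tau)$ in $A$ has $\tau(\alpha)=\beta$, \emph{forbid} the monomial $u_{1,i_1}\cdots u_{k-1,i_{k-1}}v_{i_k,\alpha,\beta}$. All forbidden monomials vanish on $A$. Now let $(i,\tau)$ be a key outside $A$. The polynomial $\tau$ agrees with each of the at most $B$ polynomials stored at $i$ in fewer than $B$ points. Hence it differs from all of them at some $\alpha$, and a forbidden monomial equals $1$ on its transcript.

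Thus $A$ is defined by three kinds of conditions: the padding is zero, each gate is correct, and the forbidden monomials vanish. For $k\ge3$ these form a $k$-CNF. For the second claim, consider a gate with inputs $x,y$ whose output is $1-z$. The quadratic $xy-2xz-2yz+3z$ is zero when $z=xy$, and is at least $1$ on the other Boolean points. Add these quadratics, the padding variables and the forbidden monomials. The sum has degree at most $k$, is zero on $A$, and is at least $1$ elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wide}]
Let $\calU$ be uniform on $\Lambda$, and let $f_J$ be the indicator of $\{a_j:j\in J\}$. Put $N=\lceil2C_1(n+1)^k\rceil$ and $\delta=m^k/N=\Theta(\log^{-4k}n)$. We check the conditions of Lemma \ref{lem:reduction} with $\eps_0=1/10$.

Among at most $m^k$ atoms, some index appears more than $B$ times with probability at most $m^k/(B+1)!=o(1)$. So (a) follows from Lemma \ref{lem:dictionary}.

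For (b), apply Lemma \ref{lem:vc} to the atoms in $J$, and let $h$ be any degree-$k$ PTF. If $\Pr_\calU[h=1]\ge1/4$, then $h$ differs from $f_J$ on a set of $\calU$-mass at least $1/4-N/|\Lambda|$. Otherwise $h(a_j)=0$ for at least $|J|/2\ge N/4$ indices $j\in J$, and these have $\mu$-mass at least $1/4$. In both cases the distance under $\calD_\mu$ is at least $1/8-o(1)$.

Finally, $f_J(x)\ne f_I(x)$ only if $x=a_j$ for some $j\notin I$. So (c) holds with $\eta=N/|\Lambda|=n^{-\omega(1)}$.
\end{proof}

\section{Testing Algorithm for 2-CNFs}\label{sec:alg}

\subsection{Preprocessing}

Draw $O(n\log n/\eps)$ samples, and let $A$ be the set of $1$-strings among them. Let $H$ be the set of strings that satisfy every equation $x_i=b$ or $x_i\oplus x_j=b$ that holds throughout $A$. If $A$ is empty, so is $H$. Note that $H$ is defined by a $2$-CNF.

\begin{lemma}\label{lem:pre}
For any $f$, with probability at least $0.99$ the $1$-strings outside $H$ have mass at most $\eps/4$.
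\end{lemma}

\begin{proof}
A nonempty $H$ is specified by equating each variable with a constant or a literal, so there are at most $(2n+2)^n+1$ candidates. A candidate that misses more than $\eps/4$ mass of $1$-strings contains all the $1$-strings among $m$ samples with probability at most $(1-\eps/4)^m$. Take a union bound.
\end{proof}

Assume that $A\ne\emptyset$. The equations partition the nonconstant variables into classes, and we keep one representative of each class. This identifies $H$ with a Boolean cube, and from now on literals refer to representatives. A \emph{clause} has the form $\bar u\vee\bar v$ for literals $u,v$ of different variables. It is \emph{valid} if all $1$-strings in $H$ satisfy it.

Every literal is true in some string of $A$. Hence, if $f$ is a $2$-CNF, its restriction to $H$ is the conjunction of the valid clauses. Let $\ct(u)$ be the number of strings of $A$ in which $u$ is true. Then
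\begin{equation}\label{eq:order}
\bar u\vee\bar v\text{ is valid}\quad\Longrightarrow\quad\ct(u)<\ct(\bar v).
\end{equation}
Indeed, $u$ implies $\bar v$ on $A$. If the counts were equal, then $u=\bar v$ would hold throughout $A$, and the two variables would be in the same class.

\subsection{\textsc{FindClause}}

For $x,y\in H$, list the literals that are true in $y$ and false in $x$ in nonincreasing order of $\ct$, breaking ties by index. Starting from $x$, make them true one at a time. Call the resulting sequence of strings $\Path(x,y)$.

\begin{lemma}\label{lem:path}
Let $f(x)=1$. If a string on $\Path(x,y)$ violates a valid clause, then so does $y$, and the clause is the same.
\end{lemma}

\begin{proof}
Let $z$ be on the path and violate the valid clause $\bar u\vee\bar v$. Since $x$ satisfies the clause, we may assume that $u$ is false in $x$. Then $u$ was made true on the way to $z$, so it is true in $y$. Suppose that $v$ is false in $y$. As $v$ is true in $z$, the literal $\bar v$ is on the list and has not been reached at $z$. This gives $\ct(\bar v)\le\ct(u)$, contradicting \eqref{eq:order}.
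\end{proof}

We write $w[u]$ for the string obtained from $w$ by making the literal $u$ true. The two searches in Algorithm \ref{alg:find} are well defined for every $f$. In particular, the second runs from the $0$-string $w_0[u]=z[u]$ to the $1$-string $w_t[u]=b$.

\begin{algorithm}[t]
\caption{$\textsc{FindClause}(f,A,y)$}\label{alg:find}
\begin{algorithmic}[1]
\Require Oracle access to $f$, the set $A$, and a $0$-string $y\in H$
\State Let $a$ be the first string of $A$. By binary search on $\Path(a,y)$, find consecutive strings $z$ and $z[u]$ with $f(z)=1$ and $f(z[u])=0$
\State Let $b$ be the first string of $A$ in which $u$ is true, and let $(w_0,\ldots,w_t)=\Path(z,b)$
\State By binary search, find $s$ with $f(w_s[u])=0$ and $f(w_{s+1}[u])=1$
\State Let $v$ be the literal that is true in $w_s[u]$ and false in $w_{s+1}[u]$
\State \Return $\bar u\vee\bar v$ if $y$ violates it; \Return $\nil$ otherwise
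\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:find}
\textsc{FindClause} is deterministic and makes $O(\log n)$ queries. For an arbitrary $f$, it returns $\nil$ or a clause violated by $y$. If $f$ is a $2$-CNF, it always returns a clause, and this clause is valid.
\end{lemma}

\begin{proof}
Only the last statement needs an argument. Since $z$ and $b$ are $1$-strings, Lemma \ref{lem:path} shows that $w_s$ is a $1$-string. The $0$-string $w_s[u]$ violates some valid clause $C$. This clause involves the variable of $u$ because $w_s$ satisfies it, and it involves the variable of $v$ because $w_{s+1}[u]$ satisfies it. Hence $C=\bar u\vee\bar v$. A path flips each variable at most once, so $v$ is true in $w_0=z$. Thus $z[u]$ violates $C$, and Lemma \ref{lem:path} applied to $\Path(a,y)$ shows that $y$ violates $C$.
\end{proof}

\subsection{The main testing algorithm}

\begin{algorithm}[t]
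\caption{$\textsc{Test2CNF}(f,\calD,\eps)$}\label{alg:test}
\begin{algorithmic}[1]
\Require Oracle access to $f$, sampling access to $\calD$, and $\eps>0$
\State Compute $A$ and $H$; \textbf{accept} if $A$ is empty
\State Draw two independent sequences $P$ and $Q$ of $O(n/\eps)$ samples
\State Run $\textsc{FindClause}(f,A,y)$ for each $0$-string $y\in Q\cap H$
\State \textbf{reject} if some run returns $\nil$, or returns a clause violated by a $1$-string in $P\cap H$
\State \textbf{accept}
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:2cnf}]
Algorithm \ref{alg:test} makes $O(n\log n/\eps)$ queries and runs in polynomial time. By Lemma \ref{lem:find} it never rejects a $2$-CNF.

Let $f$ be $\eps$-far from $2$-CNFs, and fix an $A$ for which the conclusion of Lemma \ref{lem:pre} holds. Then $A\neq\emptyset$, because $f$ is $\eps$-far from the zero function. We may assume that the $0$-strings in $H$ on which \textsc{FindClause} returns $\nil$ have mass less than $\eps/4$, since otherwise $Q$ contains one with probability $0.99$. Let $\nu(C)$ be the mass of the $0$-strings in $H$ on which it returns $C$. Call $C$ \emph{heavy} if $\nu(C)\ge\eps/(16n^2)$. There are at most $2n^2$ clauses, so those that are not heavy have total $\nu$-mass at most $\eps/8$.

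Reveal $P$ one sample at a time, and let $V$ be the set of heavy clauses violated by the $1$-strings in $H$ seen so far. Suppose that $\nu(V)<\eps/8$. Let $g$ be the $2$-CNF that consists of the equations of $H$ and the heavy clauses outside $V$. It can differ from $f$ only on
\begin{enumerate}
\item $1$-strings outside $H$;
\item $0$-strings in $H$ that yield $\nil$;
\item $0$-strings in $H$ whose clause is in $V$ or is not heavy; and
\item $1$-strings in $H$ that violate a heavy clause outside $V$.
\end{enumerate}
Each of the first three sets has mass at most $\eps/4$, so the fourth has mass at least $\eps/4$. Thus, as long as $\nu(V)<\eps/8$, each sample enlarges $V$ with probability at least $\eps/4$. By a Chernoff bound, with probability $0.99$ we end with $\nu(V)\ge\eps/8$ or $|V|\ge n$. Either way $\nu(V)\ge\eps/(16n)$. Then, with probability $0.99$, some string of $Q$ yields a clause in $V$, and the algorithm rejects.
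\end{proof}

\section{An $n^{1-o(1)}$ Lower Bound for 2-CNFs}\label{sec:2cnflb}

A subset of $\{0,1\}^n$ is the solution set of a $2$-CNF if and only if it is closed under the coordinatewise majority of three strings \cite{Sch78}. So the atoms of Section \ref{sec:warm} can no longer be isolated from each other. We add their majorities to the function, and show that these are equally hard to guess.

Let $r=\lceil\sqrt{\log n}\rceil$ and $m=2^{3r}$, and fix $G=\lfloor n/m\rfloor$ disjoint \emph{blocks} of $m$ variables. A sample of $\calU$ picks a uniform block, fills it with uniform bits, and is zero elsewhere. Put $N=G\lceil C\log n\rceil$ for a large constant $C$, and define $\delta$ by $\delta N=G4^{-r}$.

For $S\subseteq[N]$, let $\langle S\rangle$ be the closure of $\{a_j:j\in S\}\cup\{0^n\}$ under majority. Set $f_J(x)=1$ if and only if $x\in\langle S\rangle$ for some $S\subseteq J$ of size at most $r$ whose atoms are supported in a common block. Each member of $\langle S\rangle$ results from applying a Boolean function $g$, built from majorities and the constant $0$, coordinatewise to the atoms in $S$. If $g$ does not depend on one of its arguments, that atom can be replaced by $0^n$. The number of ways to choose a sequence of at most $r$ atoms and a function $g$ of them is at most
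\[
Z:=(r+1)N^r2^{2^r}=2^{O(2^r)}.
\]

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:2cnf}]
We verify Lemma \ref{lem:reduction} with $\eps_0=1/32$ and $\eta=n^{-\omega(1)}$. This suffices, because $N\delta^2/\log N=n/2^{O(r)}$.

(a) If $|J|\le G4^{-r}$, some block receives more than $r$ atoms with probability at most $G4^{-r(r+1)}\le1/n$. Otherwise $f_J^{-1}(1)$ is a union of majority-closed sets, one for each block, all containing $0^n$. This union is closed under majority. Indeed, three strings from distinct blocks have majority $0^n$. If $x,y$ come from one block and $z$ from another, the majority of $x,y,z$ equals that of $x,y,0^n$.

(b) Fix a block and a clause on one or two of its variables. The expected number of $j\in J$ such that $a_j$ is drawn in this block and violates the clause is at least $N/(8G)$. By a Chernoff bound and a union bound, with probability $1-o(1)$ all of these numbers are at least $N/(16G)$.

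Now restrict an arbitrary $2$-CNF $h$ to the strings supported in one block. If the restriction is identically $1$, it errs on all but at most $Z=o(2^m)$ of those strings. If not, it implies a clause as above, and so it rejects atoms of that block of $\mu$-mass at least $1/(16G)$. In either case the block contributes at least $1/(32G)$ to the distance under $\calD_\mu$.

(c) Suppose that $f_J(x)\ne f_I(x)$. Then $f_J(x)=1$ and $f_I(x)=0$. Taking a minimal $S$ with $x\in\langle S\rangle$, we can write $x=g(a_{j_1},\ldots,a_{j_s})$, where $s\le r$, the indices are distinct, the atoms were drawn in the same block, $j_1\notin I$, and $g$ depends on its first argument.

Fix the indices and $g$, and condition on the atoms being drawn in a given common block. Choose $\sigma$ with $g(0,\sigma)\ne g(1,\sigma)$. Let $Y$ be the number of coordinates of the block at which $a_{j_2},\ldots,a_{j_s}$ show the pattern $\sigma$. Given $x$ and these atoms, the bits of $a_{j_1}$ in the block are still uniform, so the equation holds with probability at most $2^{-Y}$. Since $Y$ is binomial with parameters $m$ and $2^{1-s}$,
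\[
\mathbb E\big[2^{-Y}\big]=(1-2^{-s})^m\le e^{-4^r}.
\]
A union bound gives $\eta=Ze^{-4^r}=n^{-\omega(1)}$.
\end{proof}

\section{An $\Omega(n^{2-\gamma})$ Lower Bound for 2-Decision Lists}\label{sec:2dl}

Fix an integer $d\ge10$, and put $c=d^2+d$ and $r=d+1$. Let $K$ be a large integer, $M=K^d$ and $\Sigma=\mathbb Z_{2K}$. Hidden constants in this section may depend on $d$. We will prove a lower bound of $\Omega(K^{d-1})$ queries with $O(K^{(d+9)/2})$ variables.

\subsection{Locked arrays}

We encode an array $z^0$ over $\Sigma$ in $d$ stages, obtaining arrays $z^1,\ldots,z^d$. The positions of $z^t$ are said to be at \emph{level} $t$. They are the pairs $(w,i)\in W_t\times[K]^d$, where
\[
W_0=[r],\qquad W_t=W_{t-1}\times[c]\times\{0,1\}\times\{\own,\sh\}.
\]
We call $i$ the \emph{address} of the position, and the coordinates of $i$ its \emph{digits}. Each $W_t$ has constant size.

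A \emph{line} at level $t-1$ consists of $K$ positions that have the same $w$ and the same digits, except for the $t$-th digit. To obtain $z^t$, we encode each line of $z^{t-1}$ independently as follows.
\begin{enumerate}
\item Add $K$ dummy members to the line, with symbol $0$. Number the $2K$ members by $\Sigma$, so that the number $\#p$ of a position $p$ is its $t$-th digit.
\item Split the symbol of each member into $c$ \emph{shares}, uniform in $\Sigma$ subject to summing to that symbol.
\item For each $j\in[c]$, create a \emph{table} of $2K$ \emph{cells} $(b,a)\in\{0,1\}\times[K]$. Assign the cells to the members by a uniformly random bijection. The member assigned to a cell is its \emph{owner}.
\item The cell $(b,a)$ of table $j$ stores the number of its owner at position $((w,j,b,\own),i)$, and the $j$-th share of its owner at position $((w,j,b,\sh),i)$. Here $i$ has $t$-th digit $a$ and agrees with the line in the other digits.
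\end{enumerate}

The \emph{children} of a position at level $t-1$ are the $2c$ positions in the $c$ cells that it owns. Each position $p$ at level $0$ is thus the root of a tree of constant size, and these trees are disjoint. The \emph{opening} of $p$ consists of this tree, together with the symbols at all of its positions.

\begin{lemma}\label{lem:lock}
Fix a set $I$ of positions at level $0$. Consider an algorithm that receives the openings of the positions in $I$ and makes fewer than $K^{d-1}$ queries to $z^d$. There is an algorithm that receives only $z^0|_I$ such that, for every $z^0$, the outputs of the two algorithms are at statistical distance $O(1/K)$.
\end{lemma}

\begin{proof}
The \emph{$t$-prefix} of a position is the sequence of its first $t$ digits. A \emph{$(t,q)$-reader} is an algorithm that receives the openings of $I$ down to level $t$ and may query $z^t$, provided that in every run its queries have at most $q$ distinct $t$-prefixes. Put $s=K^{1-1/d}$. We show that, for any fixed $z^0,\ldots,z^{t-1}$, a $(t,q)$-reader $\mathcal R$ can be simulated with error $O(1/K)$ by a $(t-1,q/s)$-reader $\mathcal R'$ that does not depend on these arrays. The lemma follows by applying this $d$ times, because $s^d=K^{d-1}$ and a $(0,q)$-reader with $q<1$ makes no queries.

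Call a member of a line \emph{open} if it belongs to the tree of a position in $I$. The reader $\mathcal R'$ draws all the bijections of stage $t$. It knows the symbols of the open and the dummy members, so it can draw their shares and extend the openings to level $t$. It then runs $\mathcal R$ and draws the other shares on demand. Any $c-1$ shares of a symbol are uniform and independent of it. So $\mathcal R'$ needs to query a symbol of $z^{t-1}$ only when $\mathcal R$ touches the last of its $c$ cells. This simulation is exact.

Call a $(t-1)$-prefix \emph{heavy} once $\mathcal R$ has queried more than $s$ distinct $t$-prefixes that extend it. We let $\mathcal R'$ abort rather than query a position whose $(t-1)$-prefix is not heavy. At most $q/s$ prefixes become heavy, so $\mathcal R'$ is a $(t-1,q/s)$-reader.

It remains to bound the probability of aborting. Fix a line and condition on the cells of its open members. At least $K$ members are not open. We can generate the rest of each table by drawing a uniform ordering of these members, and assigning the next one to each new cell that $\mathcal R$ touches. The $c$ orderings are independent. While the prefix of the line is not heavy, $\mathcal R$ has touched at most $2s$ cells of each table. An abort at this line therefore requires some member to be among the first $2s$ in all $c$ orderings. This has probability at most
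\[
2K\,(2s/K)^c=O(K^{-d}).
\]
There are $O(K^{d-1})$ lines, which gives the bound $O(1/K)$.
\end{proof}

From now on $z^0$ takes values in $\{0,1\}$. An address $i$ is \emph{full} if $z^0$ equals $1$ at all of the positions $(1,i),\ldots,(r,i)$.

\subsection{The precedence system}

A \emph{constraint} $a\leftarrow b_1,\ldots,b_\ell$ on a set of nodes has \emph{head} $a$ and \emph{body} $b_1,\ldots,b_\ell$. A real-valued ranking $\rho$ of the nodes satisfies it if $\rho(a)>\min_j\rho(b_j)$. A set of constraints is \emph{feasible} if some ranking satisfies all of them. A \emph{deadlock} is a nonempty set of constraints in which every body node is also a head. A deadlock is infeasible, as one sees by considering a head of minimum rank.

Our system has a \emph{request node} $R(p)$ and \emph{value nodes} $X(p,\sigma)$, $\sigma\in\Sigma$, for each position $p$. For $p$ at a level less than $d$, it also has \emph{sum nodes} $S_j(p,\sigma)$ for $j\in[c-1]$, and we write $S_c(p,\sigma)$ for $X(p,\sigma)$. There are four kinds of constraints.
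\begin{description}
\item[Request.] $R(p')\leftarrow R(p)$, for each position $p'$ in the tables of the line of $p$.
\item[Input.] $X(p,\sigma)\leftarrow R(p)$, for each $p$ at level $d$ and each $\sigma\in\Sigma$.
\item[Decoding.] For each $p$ at a level less than $d$, each $j\in[c]$, each cell of table $j$ of the line of $p$, with positions $p_\own$ and $p_\sh$, and all $\sigma,\beta\in\Sigma$:
\[
S_j(p,\sigma+\beta)\leftarrow S_{j-1}(p,\sigma),\ X(p_\own,\#p),\ X(p_\sh,\beta).
\]
For $j=1$ we take only $\sigma=0$ and omit $S_0$ from the body.
\item[Output.] $R((j,i))\leftarrow X((1,i),1),\ldots,X((r,i),1)$, for each position $(j,i)$ at level $0$.
\end{description}
This system $\Pi$ does not depend on the arrays. Let $\Pi(z^d)$ be obtained from it by deleting the input constraints in which $\sigma$ is not the symbol of $z^d$ at $p$.

Call $X(p,\sigma)$ \emph{true} if $\sigma$ is the symbol at $p$, and call $S_j(p,\sigma)$ \emph{true} if $\sigma$ is the sum of the first $j$ shares of $p$. The other value and sum nodes are \emph{false}. If all body nodes of a decoding constraint are true, then its head is true.

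\begin{lemma}\label{lem:feasible}
If no address is full, then $\Pi(z^d)$ is feasible.
\end{lemma}

\begin{proof}
Order the value and sum nodes by decreasing level, and within a level by increasing $j$. In this order the body of each decoding constraint precedes its head. Rank the false nodes first, in this order. Next rank the request nodes by increasing level. Rank the true nodes last, again in this order.

The request constraints are satisfied. So are the remaining input constraints, whose heads are true. A decoding constraint with a true head has its whole body ranked earlier. One with a false head has a false body node, which is ranked earlier. Each output constraint has a false body node because no address is full.
\end{proof}

For a position $p$ at level $0$, let $T(p)\subseteq\Pi(z^d)$ consist of the following constraints:
\begin{enumerate}
\item the output constraint with head $R(p)$;
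\item for each internal position $p'$ in the tree of $p$, the request constraints from $p'$ to its children, and the $c$ decoding constraints for $p'$ whose body nodes are all true; and
\item for each leaf in the tree of $p$, its remaining input constraint.
\end{enumerate}
The set $T(p)$ has constant size and is determined by the opening of $p$. Its heads are the request nodes and the true nodes of all positions in the tree. Since the trees are disjoint, we obtain the following.

\begin{lemma}\label{lem:deadlock}
If $i$ is full, then $T((1,i))\cup\cdots\cup T((r,i))$ is a deadlock. The deadlocks of distinct full addresses have no node in common.
\end{lemma}

We will also use the regularity of $\Pi$. The \emph{address} of a node is that of its position. Its \emph{type} is the rest of its description: its kind, its level, and the values of $w$, $j$ and $\sigma$. There are $O(K)$ types. The nodes of a constraint have distinct types, and their addresses agree outside one digit, which we call the \emph{axis} of the constraint. (The axis is $t$ for a constraint between levels $t-1$ and $t$, and we take it to be $1$ for input and output constraints.)

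The \emph{shape} of a constraint lists its axis and, for each of its nodes, the type and the digit on the axis. A constraint is determined by its shape and the other $d-1$ digits. There are $O(K^4)$ shapes. Indeed, up to a constant number of choices, the shape of a decoding constraint is specified by $\sigma$, $\beta$, and the axis digits of $p$ and of the cell. The other kinds of constraints have fewer shapes.

\subsection{From constraints to triangles}

We turn $\Pi$ into a graph $\Gamma$ whose edges have labels in $\{0,1\}$. Each triangle will have one or two \emph{input} edges with a common label, which is also the label of the triangle. Its other edges will be \emph{outputs} and have the opposite label.

For each node $a$, create a \emph{node edge} $e_a$ with label $0$ on two new vertices. We connect the node edges using two components.
\begin{itemize}
\item A \emph{join} is a triangle on three new vertices, with two inputs labeled $0$ and one output labeled $1$.
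\item A \emph{wire} runs from an edge $v_0v_1$ to a disjoint edge $v_hv_{h+1}$, where $h=6$ if their labels are equal and $h=7$ otherwise. It has new vertices $v_2,\ldots,v_{h-1}$ and triangles $v_jv_{j+1}v_{j+2}$ for $0\le j<h$. The only input of this triangle is $v_jv_{j+1}$. This determines the labels of the new edges.
\end{itemize}
The \emph{gadget} of $a\leftarrow b_1,\ldots,b_\ell$ is built as follows. Start with $e_{b_1}$ as the current edge. For $j=2,\ldots,\ell$, run wires from the current edge and from $e_{b_j}$ to the two inputs of a new join, whose output becomes the current edge. Finally, run a wire from the current edge to $e_a$. The gadget has constant size. We count the node edges of the constraint as part of it, and call its other vertices and edges \emph{private}.

The graph $\Gamma$ has no triangles other than those of the joins and wires, and it has no $K_4$. Indeed, node edges and joins are vertex-disjoint, and every other edge contains a new vertex of some wire. Such a vertex is adjacent to at most one end of its wire because $h\ge6$. So each clique containing it is a clique of the wire itself.

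\begin{lemma}\label{lem:edgeorder}
For a feasible subsystem of $\Pi$, the edges of its gadgets can be ordered so that the first edge of every triangle is an input.
\end{lemma}

\begin{proof}
Give $e_a$ the time $\rho(a)$, where $\rho$ satisfies the subsystem. Within one gadget, the relation that leads from the inputs of a triangle to its outputs is acyclic, and each edge is an output of at most one triangle. Choose a body node $b_j$ with $\rho(b_j)<\rho(a)$, and follow the relation along the path from $e_{b_j}$ to $e_a$. Give the private edges on this path increasing times strictly between $\rho(b_j)$ and $\rho(a)$. Give the other private edges times that exceed all values of $\rho$ and increase along the relation.

A triangle used by the path has an input that is earlier than all of its outputs. Any other triangle has only private outputs off the path, and these are later than its inputs. Sort the edges by time, breaking ties arbitrarily.
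\end{proof}

\subsection{Folding the graph}

The graph $\Gamma$ has more than $M$ vertices. We reduce their number by applying the construction of \cite{Beh46,RS78} to each digit of the address.

\begin{lemma}\label{lem:rs}
For every constant $L$ there are maps $\psi_1,\ldots,\psi_L:[K]\to Y$, with $|Y|=O(K^{(d+1)/(2d)})$, that have the following properties.
\begin{enumerate}
\item[(i)] For $\chi\ne\chi'$, the pair $(\psi_\chi(x),\psi_{\chi'}(x))$ determines $x$.
\item[(ii)] If $\chi_1,\chi_2,\chi_3$ are distinct and $\psi_{\chi_1}(x_2)=\psi_{\chi_1}(x_3)$, $\psi_{\chi_2}(x_1)=\psi_{\chi_2}(x_3)$, $\psi_{\chi_3}(x_1)=\psi_{\chi_3}(x_2)$, then $x_1=x_2=x_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\lceil((d+1)K)^{1/(2d)}\rceil$. At least $m^{2d}/(d+1)\ge K$ pairs $(u,v)\in[m]^{d+1}\times[m]^{d+1}$ have the same value of $\|v\|_2^2$. Identify $[K]$ with $K$ of these pairs, and put $\psi_\chi(u,v)=u+\chi v$. The range has size $O(m^{d+1})$, and (i) is immediate.

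For (ii), assume that $\chi_1<\chi_2<\chi_3$, write $x_j=(u_j,v_j)$, and let $y_j$ be the common value of $\psi_{\chi_j}$. Then
\[
y_2-y_1=(\chi_2-\chi_1)v_3,\qquad y_3-y_2=(\chi_3-\chi_2)v_1,\qquad y_3-y_1=(\chi_3-\chi_1)v_2.
\]
So $v_2$ is a proper convex combination of $v_1$ and $v_3$. The three vectors have the same norm, hence they are equal. It follows that the $u_j$ are equal too.
\end{proof}

We give each vertex of $\Gamma$ a \emph{color}, a \emph{role} and an \emph{address}.
\begin{itemize}
\item The two ends of $e_a$ have colors $1$ and $2$. Their role is the pair (type of $a$, color), and their address is that of $a$.
\item The private vertices of a gadget have distinct colors $3,4,\ldots$, in the order of construction. Their role is the pair (shape of the constraint, color), and their address is that of the head.
\end{itemize}
There are $O(1)$ colors and $O(K^4)$ roles. Adjacent vertices have different colors. The vertices of one gadget have distinct roles, and their addresses agree outside the axis.

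The \emph{name} of a vertex with color $\chi$ and address $i$ consists of its role and the tuple $(\psi_\chi(i_1),\ldots,\psi_\chi(i_d))$. Let $G$ be obtained from $\Gamma$ by identifying vertices that have the same name. The number of vertices of $G$ is
\begin{equation}\label{eq:size}
O(K^4|Y|^d)=O(K^{(d+9)/2}).
\end{equation}

\begin{lemma}\label{lem:fold}
The identification is a bijection on edges and on triangles, and $G$ has no $K_4$.
\end{lemma}

\begin{proof}
We first recover an edge of $\Gamma$ from the names of its ends. Their roles tell us whether it is a node edge. If so, they give the type of the node, and Lemma \ref{lem:rs}(i) gives its address. If not, they give the shape of the constraint, and Lemma \ref{lem:rs}(i) gives the digits outside the axis. This determines the gadget, and the roles determine the two vertices within it.

Next, let $xyz$ be a triangle of $G$, and let $e_{xy},e_{xz},e_{yz}$ be the preimages of its edges. The three colors are distinct, so one of the names, say $x$, has a private role. Then $e_{xy}$ and $e_{xz}$ are private edges of constraints of the same shape. Let $t$ be the axis of this shape. The edge $e_{yz}$ is a node edge or a private edge of a constraint of that shape, since any private role of $y$ or $z$ has the same shape as the role of $x$.

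For each of the three edges, therefore, the addresses of its two ends agree outside digit $t$. By Lemma \ref{lem:rs}(ii), applied to each digit other than $t$, these digits are the same for all three edges. Hence the private edges among the three lie in a single gadget, where roles identify vertices. If $e_{yz}$ is private, the three edges form a triangle of that gadget. Otherwise $y$ and $z$ have the roles of the two ends of a node edge. Then $e_{xy}$ and $e_{xz}$ form a triangle with the unique node edge of that type in the gadget. In both cases $xyz$ is the image of a triangle of $\Gamma$, which is unique by the first paragraph.

Finally, in a $K_4$ of $G$, any two edges at a vertex lie in a common triangle. So their preimages share the end that has this name. The preimage would then be a $K_4$ in $\Gamma$, which is impossible.
\end{proof}

\subsection{The function and its distance from 2-decision lists}

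Identify the vertices of $G$ with variables, adding isolated vertices if there are fewer than $n$. Edges and triangles of $G$ inherit their labels from $\Gamma$. Let $G(z^d)$ be obtained from $G$ by deleting the private edges of the constraints outside $\Pi(z^d)$. Define
\[
f(x)=\begin{cases}\text{the label of }\supp(x)&\text{if $\supp(x)$ is an edge or a triangle of $G(z^d)$},\\ 0&\text{otherwise.}\end{cases}
\]
An edge or triangle of $G$ contains private edges of at most one gadget. Hence \emph{each query to $f$ can be answered with at most one query to $z^d$}.

\begin{lemma}\label{lem:yes}
If no address is full, then $f$ is a monotone $2$-decision list.
\end{lemma}

\begin{proof}
Begin with the rules $(x_u\wedge x_v,0)$ for all non-edges $uv$ of $G(z^d)$. Continue with one rule for each edge, which outputs its label, in the order given by Lemmas \ref{lem:feasible} and \ref{lem:edgeorder}. End with the default value $0$. The list outputs $0$ on non-cliques and on sets of size at most one. It is correct on edges, and it is correct on triangles because their first edge is an input. By Lemma \ref{lem:fold} there are no other cliques.
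\end{proof}

For a constraint $\kappa$, let $P(\kappa)$ be the set of strings whose support is an edge or a triangle of its gadget in $G$. We must now account for decision lists that use negative literals or rules with one literal. The next lemma shows that such rules can help with only $O(n)$ edges.

\begin{lemma}\label{lem:no}
For every $2$-decision list $g$ there is a set of at most $2n$ \emph{bad} pairs of vertices with the following property. Every deadlock in $\Pi(z^d)$ contains a constraint $\kappa$ such that $P(\kappa)$ contains a bad pair or a string on which $g\ne f$.
\end{lemma}

\begin{proof}
For a set $S$ of vertices, let $\tm(S)$ be the index of the first rule of $g$ that its indicator satisfies. Call $\{u,v\}$ bad if $\bar x_v$ occurs in the first rule satisfied by $\{u\}$, or vice versa. There are at most $2n$ bad pairs. We claim that a triangle $\Delta$ with no bad edge satisfies
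\begin{equation}\label{eq:time}
\tm(\Delta)=\min\{\tm(e):e\text{ is an edge of }\Delta\}.
\end{equation}
A rule satisfied by $\Delta$ has at most two positive literals, so it is satisfied by an edge of $\Delta$. Conversely, consider the first rule satisfied by an edge $e$ of $\Delta$. If it has no negative literal, then $\Delta$ satisfies it. Otherwise it has at most one positive literal, so it is satisfied by $\{u\}$ for some $u\in e$. The first rule satisfied by $\{u\}$ negates no vertex of $\Delta$, since $\Delta$ has no bad edge. So $\Delta$ satisfies that rule, and $\tm(\Delta)\le\tm(\{u\})\le\tm(e)$. This proves \eqref{eq:time}.

Now suppose that $P(\kappa)$ contains no bad pair and that $g=f$ on $P(\kappa)$. Let $\Delta$ be a triangle of the gadget. The rule at $\tm(\Delta)$ outputs the label of $\Delta$, so no output edge of $\Delta$ has this time. By \eqref{eq:time}, some input of $\Delta$ is strictly earlier than all of its outputs. Each private input edge is itself an output of a triangle of the gadget. Walking backwards from the node edge of the head, we therefore reach the node edge of a body node with a strictly smaller time. Thus the ranking $\rho(a)=\tm(e_a)$ satisfies $\kappa$. This cannot hold for all constraints of a deadlock.
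\end{proof}

\subsection{Putting it all together: Proof of Theorem \ref{thm:2dl}}

We define two distributions $\calD_{YES}$ and $\calD_{NO}$ over pairs $(f,\calD)$. Independently for each address $i$, choose the $r$ bits of $z^0$ at $(1,i),\ldots,(r,i)$ uniformly, subject to a parity condition. The number of zeros is odd in $\calD_{YES}$ and even in $\calD_{NO}$. Encode $z^0$, and let $f$ be the function defined above. To sample from $\calD$, choose a uniform position $p$ at level $0$, then a uniform $\kappa\in T(p)$, and then a uniform string of $P(\kappa)$.

\begin{proof}[Proof of Theorem \ref{thm:2dl}]
Given $n$, by \eqref{eq:size} we can choose $K$ so that $G$ has at most $n$ vertices and $n=\Theta(K^{(d+9)/2})$. Since $d\ge10$, we have $n=o(M)$.

Under $\calD_{YES}$ no address is full, so $f$ is a monotone $2$-decision list by Lemma \ref{lem:yes}.

Under $\calD_{NO}$ each address is full with probability $2^{1-r}$. So with probability $1-o(1)$ at least $2^{-r}M$ addresses are full. By Lemmas \ref{lem:deadlock} and \ref{lem:fold}, they give that many deadlocks whose gadgets use disjoint sets of edges of $G$. Every string of these gadgets has mass at least $\alpha/M$ under $\calD$, for a constant $\alpha>0$ that depends only on $d$. By Lemma \ref{lem:no}, every $2$-decision list errs on at least $2^{-r}M-2n$ of these strings. Hence $f$ is $\eps$-far from $2$-decision lists for $\eps=\alpha2^{-r-1}$.

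Consider a tester with $q<K^{d-1}=M/K$. Let $I$ be the set of positions $p$ chosen while generating its $q$ samples. These positions are independent of the arrays. The probability that $I$ contains all $r$ positions of some address is at most
\[
M\left(\frac{q}{rM}\right)^r\le K^{d-r}=\frac1K.
\]
Condition on a sequence of positions for which this does not happen. Then $z^0|_I$ is uniform under both $\calD_{YES}$ and $\calD_{NO}$. The samples can be generated from the openings of $I$, and each query to $f$ costs at most one query to $z^d$. By Lemma \ref{lem:lock}, the acceptance probabilities under the two distributions differ by $O(1/K)$, so the tester is not correct.

Every tester therefore makes
\[
\Omega(K^{d-1})=\Omega\big(n^{2-20/(d+9)}\big)
\]
queries. Choosing $d\ge\max\{10,20/\gamma\}$ completes the proof.
\end{proof}

\begin{thebibliography}{CFH+26}

\bibitem[BCL22]{BCL22}
J.~Bootle, A.~Chiesa, and S.~Liu.
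Zero-knowledge IOPs with linear-time prover and polylogarithmic-time verifier.
In \emph{EUROCRYPT}, 2022.

\bibitem[Beh46]{Beh46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proceedings of the National Academy of Sciences}, 32(12):331--332, 1946.

\bibitem[BFH21]{BFH21}
E.~Blais, R.~Ferreira Pinto Jr., and N.~Harms.
VC dimension and distribution-free sample-based testing.
In \emph{STOC}, pages 504--517, 2021.

\bibitem[CFH+26]{CFH26}
X.~Chen, R.~Ferreira Pinto Jr., N.~Harms, S.~Patel, and R.~A. Servedio.
Distribution-free halfspace testing with samples.
arXiv:2608.11346, 2026.

\bibitem[CFP24]{CFP24}
X.~Chen, Y.~Fei, and S.~Patel.
Distribution-free testing of decision lists with a sublinear number of queries.
In \emph{STOC}, 2024. arXiv:2404.11103.

\bibitem[CP22]{CP22}
X.~Chen and S.~Patel.
Distribution-free testing for halfspaces (almost) requires PAC learning.
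In \emph{SODA}, pages 1715--1743, 2022.

\bibitem[CX16]{CX16}
X.~Chen and J.~Xie.
Tight bounds for the distribution-free testing of monotone conjunctions.
In \emph{SODA}, pages 54--71, 2016.

\bibitem[DR11]{DR11}
E.~Dolev and D.~Ron.
Distribution-free testing for monomials with a sublinear number of queries.
\emph{Theory of Computing}, 7(1):155--176, 2011.

\bibitem[Fei26]{Fei26}
Y.~Fei.
Testing properties of edge distributions.
arXiv:2603.22702, 2026.

\bibitem[GGR98]{GGR98}
O.~Goldreich, S.~Goldwasser, and D.~Ron.
Property testing and its connection to learning and approximation.
\emph{Journal of the ACM}, 45(4):653--750, 1998.

\bibitem[GS09]{GS09}
D.~Glasner and R.~A. Servedio.
Distribution-free testing lower bound for basic Boolean functions.
\emph{Theory of Computing}, 5(10):191--216, 2009.

\bibitem[KPT97]{KPT97}
J.~Kilian, E.~Petrank, and G.~Tardos.
Probabilistically checkable proofs with zero knowledge.
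In \emph{STOC}, 1997.

\bibitem[KS64]{KS64}
W.~H. Kautz and R.~C. Singleton.
Nonrandom binary superimposed codes.
\emph{IEEE Transactions on Information Theory}, 10(4):363--377, 1964.

\bibitem[MSS04]{MSS04}
R.~H. M\"ohring, M.~Skutella, and F.~Stork.
Scheduling with AND/OR precedence constraints.
\emph{SIAM Journal on Computing}, 33(2):393--415, 2004.

\bibitem[Riv87]{Riv87}
R.~L. Rivest.
Learning decision lists.
\emph{Machine Learning}, 2(3):229--246, 1987.

\bibitem[RS78]{RS78}
I.~Z. Ruzsa and E.~Szemer\'edi.
Triple systems with no six points carrying three triangles.
In \emph{Combinatorics (Keszthely, 1976)}, pages 939--945, 1978.

\bibitem[Sch78]{Sch78}
T.~J. Schaefer.
The complexity of satisfiability problems.
In \emph{STOC}, pages 216--226, 1978.

\bibitem[SSBD14]{SSBD14}
S.~Shalev-Shwartz and S.~Ben-David.
\emph{Understanding Machine Learning: From Theory to Algorithms}.
Cambridge University Press, 2014.

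\bibitem[Tur93]{Tur93}
G.~Tur\'an.
Lower bounds for PAC learning with queries.
In \emph{COLT}, pages 384--391, 1993.

\bibitem[Val84]{Val84}
L.~G. Valiant.
A theory of the learnable.
\emph{Communications of the ACM}, 27(11):1134--1142, 1984.

\bibitem[WY19]{WY19}
Y.~Wu and P.~Yang.
Chebyshev polynomials, moment matching, and optimal estimation of the unseen.
\emph{Annals of Statistics}, 47(2):857--883, 2019.

\end{thebibliography}
\end{document}
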